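# The star, extreme and planar constants in Schmidt's discrepancy theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $c^*$ and $c$ be the optimal constants in Schmidt's theorem for the star and the extreme discrepancy of sequences in $[0,1)$. We prove that $c=2c^*$, and that the minimal star discrepancy of $N$ points in the unit square is $(c^*+o(1))\log N$. We also prove
$$0.0845<c^*\le \frac1{20\log\varphi}=0.1039\ldots,$$
where $\varphi$ is the golden ratio. The best previous bounds were $0.0656$ and $0.2223$.

## 1. Introduction

Discrepancies are unnormalised, logarithms are natural, and implied constants are absolute. For a sequence $X=(x_n)_{n\ge0}$ in $[0,1)$ put
$$E_k(x)=\#\{n<k:x_n<x\}-kx\qquad(0\le x\le1).$$
The star discrepancy of the first $k$ terms is $\|E_k\|=\sup|E_k|$. Their extreme discrepancy is $\operatorname{osc}E_k=\sup E_k-\inf E_k$. By Schmidt's theorem [14], the constants
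$$c^*=\inf_X\limsup_{k\to\infty}\frac{\|E_k\|}{\log k},\qquad c=\inf_X\limsup_{k\to\infty}\frac{\operatorname{osc}E_k}{\log k}$$
are positive. The planar form of the theorem says that
$$D^*(N)=\inf_{P\subset[0,1)^2,\ |P|=N}\ \sup_{0\le t,x\le1}\big|\#(P\cap[0,t)\times[0,x))-Ntx\big|$$
has order $\log N$.

### Previous results

The best constants have been studied since the 1970s; see Pausinger's survey [13]. To my knowledge the records are as follows.

| | lower bound | upper bound |
|---|---|---|
| $c^*$ | $0.06566$ (Larcher–Puchhammer [10]) | $0.22223$ (Ostromoukhov [11]) |
| $c$ | $0.12112$ (Larcher [9]) | $0.35350$ (Ostromoukhov [11]) |

The lower bounds improve on Béjian [1]. The upper bounds improve Faure's $0.2236$ from 1981 [6] and $0.3668$ from 1992 [7]. The best Kronecker sequence has star constant $0.2836\ldots$ (Dupain–Sós [5]).

The constants $c^*$ and $c$ have been pursued separately. I know of no earlier relation between the three problems beyond the elementary ones, $c^*\le c\le2c^*$ and $c^*/2-o(1)\le D^*(N)/\log N\le c^*+o(1)$.

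### New results

The first theorem settles the relation between the three problems.

**Theorem 1.** We have
$$c=2c^*\qquad\text{and}\qquad \lim_{N\to\infty}\frac{D^*(N)}{\log N}=c^*.$$
Both infima $c^*$ and $c$ are attained by a single generalised van der Corput sequence in the factorial base. Generalised van der Corput sequences with one fixed base and one permutation come arbitrarily close to both.

The second theorem improves all four records.

**Theorem 2.** Let $\gamma=0.08451\ldots$ be the constant defined in (7). Then
$$\gamma\log N-O(\log\log N)\le D^*(N)\le\frac{\log N}{20\log\varphi}+O(\log\log N).$$
Consequently
$$0.0845<c^*<0.10391,\qquad 0.1690<c<0.20781.$$

The ratio between the upper and lower bounds for $c^*$ falls from $3.38$ to $1.23$. The exact value of $c^*$ is not determined here.

### Method

The starting point is an idea of Kritzinger and Wiart [8] from the study of largest empty boxes. They keep the pattern of the Fibonacci lattice but respace its coordinates, so that the competing extremal boxes become equal. Clément, Doerr, Klamroth and Paquete [4] found numerically that respacing also lowers the star discrepancy.

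Respacing the $x$-coordinates adds a term of the form $t\,g(x)$ to the planar discrepancy function, and this has no effect near $t=0$. In Section 2 we instead make the correction, scale by scale, in a thin boundary layer. The full term $g(x)$ then becomes available at a cost of $O(\log\log N)$. This gives Theorem 1 in Section 3.

In Section 4 we choose $g$ so that all rows of the Fibonacci lattice have the same oscillation, which gives the upper bound. The lower bound, in Section 5, is a separate argument.

### Notation

For a permutation $\sigma$ of $\{0,\dots,N-1\}$ and integers $0\le k,j\le N$, put
$$\Delta_\sigma(k,j)=\#\{n<k:\sigma(n)<j\}-kj/N,$$
$$d^*(\sigma)=\max|\Delta_\sigma|,\qquad d(\sigma)=\max_k\operatorname{osc}\Delta_\sigma(k,\cdot).$$
Let $d_N^*$ and $d_N$ be the minima over $\sigma$.

The function $\Delta_\sigma$ vanishes when $k$ or $j$ is $0$ or $N$, and $\Delta_{\sigma^{-1}}(k,j)=\Delta_\sigma(j,k)$. The reflection $\sigma'=N-1-\sigma$ satisfies $\Delta_{\sigma'}(k,j)=-\Delta_\sigma(k,N-j)$. For the sequence $x_n=\sigma(n)/N$ we have
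$$|E_k(x)-\Delta_\sigma(k,\lceil Nx\rceil)|\le1.\tag{1}$$

## 2. Realising a one-variable correction

Let $M\ge2$. Write $F\prec h$ if, for every affine function $\ell$,

- $h\le\ell$ on $[0,1]$ implies $F\le\ell+O(\log M)$, and
- $h\ge\ell$ on $[0,1]$ implies $F\ge\ell-O(\log M)$.

**Proposition 3.** Let $x_0,\dots,x_{N-1}\in[0,1)$, and let $g:[0,1]\to\mathbb R$ be any function with $g(0)=g(1)=0$. Suppose that $h_k=E_k+g$ satisfies $\|h_k\|\le M$ for $0\le k\le N$. Then there is a permutation $\sigma$ such that, for every $k$, the function $j/N\mapsto\Delta_\sigma(k,j)$ is $\prec h_k$. In particular,
$$d_N^*\le\max_k\|h_k\|+O(\log M),\qquad d_N\le\max_k\operatorname{osc}h_k+O(\log M).$$

Let $G_l=2^{-l}\mathbb Z\cap[0,1]$, and let $I_lF$ be the piecewise linear interpolant of $F$ on $G_l$. We may assume that $M$ is an integer and, after enlarging it, that $\|h_k\|\le M-1$. Put $n_l=9M(2^l-1)$.

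**Lemma 4.** Let $x_0,\dots,x_{K-1}$ and $g$ be as above, with $\|h_k\|\le M-1$ for $k\le K$. Suppose that $n_L\le K\le n_{L+1}$. Then there are $y_0,\dots,y_{K-1}\in[0,1)$ whose discrepancy functions $\tilde E_k$ satisfy
$$\tilde E_k\prec h_k\quad(0\le k\le K),\qquad \tilde E_K=I_Lh_K+O(\log M).$$

*Proof.* Replace $g$ by $\lfloor g\rfloor$. This changes each $h_k$ by at most $1$, so we may assume that $g$ is integer-valued and $\|h_k\|\le M$.

**Construction.** A half-open dyadic interval of length $2^{-l}$ has *level* $l$. It is *active* at time $k$ if $l<L$ and $k\ge n_l$. To choose $y_k$, start with $[0,1)$ and repeatedly pass to one half of the current interval $J$. Let $z$ be the midpoint of $J$.

- If $J$ is active, go left when $\tilde E_k(z)<h_k(z)$ and right when $\tilde E_k(z)>h_k(z)$. In case of equality, go left exactly when $x_k<z$.
- If $J$ is not active, go to the half containing fewer of $y_0,\dots,y_{k-1}$. Go left in case of a tie.

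The descent eventually reaches an empty inactive interval, and from then on always goes left. Let $y_k$ be the left endpoint of that interval.

For $J=[a,b)$ put $\delta_J(F)=F(z)-\frac12(F(a)+F(b))$. Then $2\delta_J(\tilde E_k)$ is the number of points in the left half of $J$ minus the number in the right half.

**Coarse scales.** We prove by induction on $l\le L$ that
$$\tilde E_k=h_k\ \text{ on }G_l\qquad(n_l\le k\le K).\tag{2}$$
For $l=0$ both sides vanish. Assume (2) for some $l<L$. Comparing times $k$ and $k+1$ shows that $x_k$ and $y_k$ lie in the same interval of level $l$ whenever $n_l\le k<K$.

Fix an interval $J$ of level $l$, and for $k\ge n_l$ consider
$$e_k=h_k(z)-\tilde E_k(z)=\delta_J(h_k)-\delta_J(\tilde E_k).$$
This is an integer. It can change only at a *visit*, meaning a time with $x_k\in J$. Once it is zero, it stays zero. Also $|\delta_J(\tilde E_{n_l})|\le\frac12$, because $J$ was inactive before time $n_l$.

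Suppose that $e_{n_l}>0$. As long as $e_k>0$, each visit changes $e_k$ by $0$ or $-1$ and increases $\delta_J(\tilde E_k)$ by $\frac12$. Throughout this period,
$$-\tfrac12\le\delta_J(\tilde E_k)<\delta_J(h_k)\le2M.$$
Hence $e_k=0$ after at most $4M+1$ visits. The case $e_{n_l}<0$ is symmetric. Since $\|h_k\|\le M$, the number of visits with $n_l\le k<n_{l+1}$ is at least
$$(n_{l+1}-n_l)2^{-l}-4M=5M.$$
This proves (2) for $l+1$.

The argument also shows that, for $k\ge n_l$, the number $\delta_J(\tilde E_k)$ is within $\frac12$ of the segment between $0$ and $\delta_J(h_k)$. Therefore
$$\tilde E_k(z)\text{ is within }\tfrac12\text{ of a convex combination of }h_k(z)\text{ and }\tfrac12(h_k(a)+h_k(b)).\tag{3}$$

**Fine scales.** Given $k\le K$, let $l\le L$ be maximal with $n_l\le k$, and put $l'=\min(l+1,L)$. By (2) and (3), $I_{l'}\tilde E_k\prec h_k$.

By (2), every interval of level $l$ contains at most $k2^{-l}+2M\le20M$ of the points $y_0,\dots,y_{k-1}$. No interval $J$ of level at least $l'$ was active before time $k$, so all these intervals satisfy $|\delta_J(\tilde E_k)|\le\frac12$. Each further refinement of the grid therefore changes the interpolant by at most $\frac12$. After $\lceil\log_2(20M)\rceil$ refinements every cell contains at most one point, and the interpolant is within $1$ of $\tilde E_k$. Thus
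$$\tilde E_k=I_{l'}\tilde E_k+O(\log M).$$
This gives the first assertion. For $k=K$ we have $l=l'=L$, and (2) gives the second. ∎

*Proof of Proposition 3.* Put $K=\lfloor N/2\rfloor$ and $K'=N-K$. Let $L$ be maximal with $n_L\le K$. Then both $K$ and $K'$ lie in $[n_L,n_{L+1}]$.

Apply Lemma 4 to the first $K$ terms, obtaining a sequence $y$. Apply it also to the first $K'$ terms of the reversed sequence $x_{N-1},x_{N-2},\dots$, with the correction $-h_N$. The corrected discrepancy functions of the reversed sequence are
$$E_N-E_{N-k}-h_N=-h_{N-k}.$$
So we obtain a sequence $y'$ with
$$E_k^{y'}\prec-h_{N-k},\qquad E_{K'}^{y'}=-I_Lh_K+O(\log M).$$

Let $\hat y$ be $y$ followed by the reversal of $y'$. Then
$$\hat E_N=E_K^y+E_{K'}^{y'}=O(\log M).$$
For $k\le K$ we have $\hat E_k=E_k^y\prec h_k$. For $k\ge K$ we have $\hat E_k=\hat E_N-E_{N-k}^{y'}\prec h_k$.

Let $\sigma(n)\in\{0,\dots,N-1\}$ be the rank of $\hat y_n$, with ties broken arbitrarily. The sets $\{n:\sigma(n)<j\}$ and $\{n:\hat y_n<j/N\}$ are nested, and their sizes differ by $|\hat E_N(j/N)|$. Hence $\Delta_\sigma(k,j)=\hat E_k(j/N)+O(\log M)$. ∎

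## 3. Proof of Theorem 1

We use the generalised van der Corput sequences of Faure [6] and Chaix–Faure [3]. Take bases $b_l\ge2$ and permutations $\sigma_l$ of $\{0,\dots,b_l-1\}$. By reflection, which preserves $d^*$, we may assume that $\sigma_l(0)\ne b_l-1$. Put $B_l=b_0\cdots b_{l-1}$. For $n=\sum a_lB_l$ with $0\le a_l<b_l$, define
$$x_n=\sum_{l\ge0}\sigma_l(a_l)/B_{l+1}.$$
The following estimate is standard.

**Lemma 5.** For $k\le B_m$ we have $\|E_k\|\le1+\sum_{l<m}(d^*(\sigma_l)+1)$.

*Proof.* Using the digits $j_l$ of $x$, split $[0,x)$ into intervals $J_0,\dots,J_{m-1}$ and a remainder. Here $J_l$ consists of the first $j_l$ of the $b_l$ subcells of a cell of length $1/B_l$. The remainder lies in one cell of length $1/B_m$, so it contributes at most $1$.

The indices of the points in a cell of length $1/B_l$ form a residue class modulo $B_l$. These points visit the subcells periodically in the order $\sigma_l(0),\sigma_l(1),\dots$. If $r$ of the indices are less than $k$, then $|r-k/B_l|\le1$, and $J_l$ contains
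$$rj_l/b_l+\Delta_{\sigma_l}(r\bmod b_l,\,j_l)$$
points. So $J_l$ contributes at most $d^*(\sigma_l)+1$. ∎

Lemma 5 in base $2$ and Proposition 3 with $g=0$ show that $d_N^*$ and $d_N$ are $O(\log N)$.

**Proposition 6.** We have
$$d_N=2d_N^*+O(\log\log N),\qquad D^*(N)=d_N^*+O(\log\log N).$$

*Proof.* Clearly $d_N\le2d_N^*$. Conversely, take $\sigma$ with $d(\sigma)=d_N$, and put
$$\mu(i)=\tfrac12\Big(\max_j\Delta_\sigma(i,j)+\min_j\Delta_\sigma(i,j)\Big).$$
Then $\mu(0)=\mu(N)=0$. Apply Proposition 3 to $x_n=\sigma^{-1}(n)/N$ and $g(x)=-\mu(\lceil Nx\rceil)$. By (1), $h_k(x)$ is within $1$ of $\Delta_\sigma(i,k)-\mu(i)$, where $i=\lceil Nx\rceil$. So $\|h_k\|\le d_N/2+1$, which gives $d_N^*\le d_N/2+O(\log\log N)$.

The sets $\{(n/N,\sigma(n)/N)\}$ show that $D^*(N)\le d_N^*+2$. Conversely, let $P=\{(t_n,x_n)\}$ have star discrepancy less than $M=D^*(N)+2$. Moving the first coordinates by at most $\varepsilon$ changes the discrepancy by at most $N\varepsilon$. So we may assume that $t_0<\dots<t_{N-1}<t_N:=1$. Then
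$$|E_k(x)-(Nt_k-k)x|\le M\qquad(0\le k\le N).$$
Taking $x=1$ gives $|Nt_k-k|\le M$, so $\|E_k\|\le2M$. Proposition 3 with $g=0$ preserves the displayed affine bounds up to $O(\log M)$. It yields a permutation $\sigma$ with
$$|\#\{n<k:\sigma(n)<j\}-jt_k|\le M+O(\log M)\qquad\text{for all }j,k.$$

The left side equals $|E_j'(t_k)|$ for the sequence $x_i'=t_{\sigma^{-1}(i)}$. On $(t_{k-1},t_k]$, the function $E'_j$ lies between $E_j'(t_k)$ and $E_j'(t_{k-1})+1$. On $[0,t_0]$ it lies between $E_j'(t_0)$ and $0$. Hence $\|E_j'\|\le M+O(\log M)$ for all $j$. A second application of Proposition 3 gives $d_N^*\le M+O(\log M)$. ∎

*Proof of Theorem 1.* Lemma 5, with constant base $N$ and an optimal permutation, gives a sequence with star constant at most $(d_N^*+1)/\log N$. Hence
$$c^*\le\liminf d_N^*/\log N.$$
Now apply Proposition 3 with $g=0$ to the first $N$ terms of any sequence with $\|E_k\|\ll_X\log k$. Taking the infimum over such sequences gives
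$$\limsup d_N^*/\log N\le c^*,\qquad \limsup d_N/\log N\le c.$$
So $d_N^*/\log N\to c^*$. By Proposition 6, $D^*(N)/\log N\to c^*$ and $2c^*\le c$. The reverse inequality follows from $\operatorname{osc}E_k\le2\|E_k\|$. The same inequality shows that the fixed-base sequences above approach both constants.

Finally, take $b_l=l+2$ and optimal permutations $\sigma_l$. For $B_{m-1}<k\le B_m$, Lemma 5 gives
$$\|E_k\|\le(c^*+o(1))\log B_m=(c^*+o(1))\log k.$$
This sequence attains $c^*$, and therefore also $c=2c^*$. ∎

## 4. The upper bound

Let $\alpha=1/\varphi$, and let $F_m$ be the Fibonacci numbers, with $F_1=F_2=1$. Put
$$C(n)=\sum_{i=1}^n\Big(\{i\alpha\}-\frac12\Big).$$
These sums are classical. We include a proof of the estimate we need.

**Lemma 7.** For $0\le n<F_m$ we have $|C(n)|\le m/20+O(1)$.

*Proof.* Write $n=\sum_{k=2}^{m-1}\varepsilon_kF_k$ with $\varepsilon_k\in\{0,1\}$ and no two consecutive ones. Ostrowski's formula ([12]; see [2, Lemma 9]) reads in this case
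$$C(n)=\sum_k(-1)^k\varepsilon_k\Big[\frac12-\alpha^k\Big(\frac{F_k+1}2+\sum_{j<k}\varepsilon_jF_j\Big)\Big].$$
Since $F_j=\alpha^{-j}/\sqrt5+O(\alpha^j)$, we get
$$\sqrt5\,C(n)=\sum_k(-1)^k\varepsilon_k\Big(\alpha-\sum_{j<k}\varepsilon_j\alpha^{k-j}\Big)+O(1).$$
When $\varepsilon_k=1$ the expression in parentheses is nonnegative, because $\alpha^2+\alpha^4+\dots=\alpha$.

To bound $C(n)$ from above we may therefore discard all odd $k$, and then all odd $j$. To bound $-C(n)$ we discard the even indices instead. In either case we are left with
$$H=\alpha\sum_{i=1}^\nu e_i-\sum_{j<i}e_ie_j\rho^{i-j},\qquad \rho=\alpha^2,\quad e_i\in\{0,1\},\quad\nu\le m/2.$$
Write $e_i=(1+s_i)/2$ with $s_i=\pm1$. Since $\sum_{r\ge1}\rho^r=\alpha$, the terms linear in the $s_i$ cancel up to $O(1)$. Using $2\alpha+1=\sqrt5$, we obtain
$$H=\frac18\Big(\sqrt5\,\nu-\sum_{i,j}s_is_j\rho^{|i-j|}\Big)+O(1).$$
The Poisson kernel with Fourier coefficients $\rho^{|r|}$ is everywhere at least $(1-\rho)/(1+\rho)=1/\sqrt5$. By Parseval's identity, the double sum is at least $\nu/\sqrt5$. Therefore $H/\sqrt5\le\nu/10+O(1)$. ∎

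Given $N$, choose $m$ with $F_{m-1}<N\le F_m$. Put $a=F_{m-1}$ and $b=F_m$, and let $\pi(n)=an\bmod b$ be the Fibonacci permutation. Define the $b$-periodic function $S$ on $\mathbb Z$ by
$$S(0)=0,\qquad S(n+1)-S(n)=\{an/b\}-\frac{b-1}{2b}.$$
Since $|\alpha-a/b|<b^{-2}$, we have $|\{n\alpha\}-\{an/b\}|<1/b$ for $0\le n<b$. So Lemma 7 gives $|S|\le m/20+O(1)$.

For $0\le j\le b$ choose $r=r(j)$ with $ar\equiv j\pmod b$. Then
$$\mathbf 1_{\pi(n)<j}-j/b=\{a(n-r)/b\}-\{an/b\}.$$
Summing over $n<k$ gives
$$\Delta_\pi(k,j)=S(k-r)-S(-r)-S(k).\tag{4}$$

Take $x_n=\pi(n)/b$ for $n<N$, and let $g(x)=S(-r(\lceil bx\rceil))$. This function vanishes at $0$ and $1$, and it cancels the middle term of (4). By (1),
$$\|h_k\|\le\operatorname{osc}h_k\le\operatorname{osc}S+2\le m/10+O(1).$$
Proposition 3 now gives
$$d_N\le\frac{\log N}{10\log\varphi}+O(\log\log N).\tag{5}$$
Together with Proposition 6, this proves the upper bound in Theorem 2.

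## 5. The lower bound

By Proposition 6, it remains to show that every permutation $\sigma$ of $N$ elements satisfies
$$d(\sigma)\ge2\gamma\log N-O(\log\log N).\tag{6}$$

The method of Liardet, used in [15] and [10], follows the maximum of the discrepancy function over windows of growing length. We replace the windows by quadratic penalties, that is, by Moreau (Hopf–Lax) envelopes. The growth of the maximum then obeys exact identities.

### 5.1 A variational inequality

Put $\beta=0.47$ and
$$Z=\frac\pi2+\beta-\sin\beta\cos\beta+2\sin\beta\,\log\cot\frac\beta2,\qquad\theta=\frac{1-\sin\beta}{Z},\qquad\gamma=\theta\sin\beta.\tag{7}$$
Numerically, $Z=2.93183\ldots$, $\theta=0.18661\ldots$ and $\gamma=0.08451\ldots$.

**Lemma 8.** There is a bounded function $\omega\ge0$ supported in $[-1,1]$ with the following property. Put $\Omega=\int\omega$. Then every bounded, compactly supported $W\ge0$ with $\int W=1$ satisfies
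$$\int\Big(\frac{W^3}{12}+\frac{q^2W}4+\omega\,\frac{W^2-q^2}4\Big)\,dq\ge(1+\Omega)\gamma.$$

*Proof.* Put
$$W_0(q)=\min\Big(\sqrt{q^2+4\gamma},\ \sqrt{(4\theta-q^2)_+}\Big),\qquad\omega(q)=\frac{(2\theta-2\gamma-q^2)_+}{\sqrt{q^2+4\gamma}}.$$
For fixed $q$, the function
$$W\mapsto W^3/12+(q^2/4-\theta)W+\omega W^2/4$$
is convex on $[0,\infty)$. Its derivative at $W_0$ is zero if $W_0>0$, and nonnegative if $W_0=0$. So $W_0$ minimises it. Also $W_0^2-q^2=4\gamma$ wherever $\omega>0$. The integral in the lemma is therefore at least $\theta+\Omega\gamma+Y$, where
$$Y=\int\Big(\frac{W_0^3}{12}+\Big(\frac{q^2}4-\theta\Big)W_0\Big)dq=\iint_{|v|\le W_0(q)/2}\Big(v^2+\frac{q^2}4-\theta\Big)\,dv\,dq.$$

Substitute $v=\sqrt r\cos\psi$ and $q=2\sqrt r\sin\psi$, so that $dv\,dq=dr\,d\psi$. The region becomes $r\le\theta$, $r\cos2\psi\le\gamma$. With $\chi=\pi/2-2\psi$ we get
$$Y=\int_0^{2\pi}\Big(\frac{r(\chi)^2}2-\theta r(\chi)\Big)d\chi,$$
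where $r(\chi)=\gamma/\sin\chi$ for $\beta<\chi<\pi-\beta$, and $r(\chi)=\theta$ otherwise. Thus
$$Y=-\tfrac12(\pi+2\beta)\theta^2+\gamma^2\cot\beta-2\theta\gamma\log\cot\tfrac\beta2=-Z\theta^2.$$
By (7), $\theta-Z\theta^2=\gamma$. ∎

### 5.2 Envelopes

Let $N$ be large and put $M=\max(2,d(\sigma))$. We may assume that $M\le\log N$.

Let $u_k$ be the $1$-periodic piecewise linear function with $u_k(j/N)=\Delta_\sigma(k,j)$. It is $N$-Lipschitz, and
$$u_0=u_N=0,\qquad\operatorname{osc}u_k\le M,\qquad|u_k-u_{k-1}|\le1.$$
For $1\le k\le N$ put $t_k=\sigma(k-1)/N$. Then
$$u_k(t)-u_{k-1}(t)=R_k(t)-t,\tag{8}$$
where $R_k(t_k)=0$, and $R_k$ rises linearly by $1$ on each interval $[t_k,t_k+1/N]+n$, $n\in\mathbb Z$, and is constant between these intervals.

Write $\lambda=e^s$, where $s$ ranges from $s_0=-\log N$ to $s_1=-\log(4M)$. Define
$$V_k(s,p)=\max_{t\in\mathbb R}\Big(u_k(t)-\frac{(t-p)^2}{2\lambda^2}\Big),$$
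and write a maximiser as $t=p+\lambda w_k(s,p)$. Comparison with $t=p$ gives
$$|w_k|\le\min(\sqrt{2M},\,2N\lambda).\tag{9}$$

We use the following standard facts about such maxima. They are locally Lipschitz in the parameters. For each $s$ the maximiser is unique for all but countably many $p$, because $V_k+p^2/(2\lambda^2)$ is convex in $p$. Where the maximiser is unique, one may differentiate with $t$ held fixed (the envelope theorem). Pointwise identities below are understood at such parameters. Thus
$$\partial_pV_k=w_k/\lambda,\qquad\partial_sV_k=w_k^2.$$
Put $\bar u_k=\int_0^1u_k$. Since $V_k$ is periodic in $p$ and $u_k\le V_k\le\max u_k$, we get
$$\int_0^1w_k\,dp=0,\qquad\int_{s_0}^{s_1}\!\!\int_0^1w_k^2\,dp\,ds\le\max u_k-\bar u_k.\tag{10}$$

### 5.3 The effect of one point

Fix $1\le k\le N$, and define
$$\Phi^-(s,q)=\max_\tau\Big(u_{k-1}(t_k+\lambda\tau)-\tfrac12(\tau-q)^2\Big),$$
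$$\Phi^+(s,q)=\max_\tau\Big(u_k(t_k+\lambda\tau)+\lambda\tau-\tfrac12(\tau-q)^2\Big).$$
The maximisers $\tau^\pm$ satisfy
$$\tau^--q=w_{k-1}(s,t_k+\lambda q),\qquad\tau^+-q=\lambda+w_k(s,t_k+\lambda q+\lambda^2).\tag{11}$$
The envelope theorem, with $\lambda\tau$ held fixed, gives
$$\partial_q\Phi^\pm=\tau^\pm-q,\qquad\partial_s\Phi^\pm=\tau^\pm(\tau^\pm-q).$$
Put
$$J=\Phi^+-\Phi^-,\qquad W=\tau^+-\tau^-,\qquad z=\tfrac12(\tau^++\tau^--q).$$
Then
$$\partial_qJ=W,\qquad\partial_sJ=2Wz,\qquad\partial_s\frac{\Phi^++\Phi^-}2=z^2+\frac{W^2-q^2}4.\tag{12}$$

By (8), the two maximised functions differ by $R_k(t_k+\lambda\tau)-t_k$. This is nondecreasing in $\tau$, so $W\ge0$. It equals $-t_k$ for $\tau\in[1-1/\lambda,0]$, and $1-t_k$ for $\tau\in[1,1/\lambda]$.

By (9) and (11), $|\tau^\pm-q|\le\sqrt{2M}+1\le2M-1$. Hence, for $2M\le|q|\le1/(2\lambda)$, both maximisers lie in the same one of these two intervals. For such $q$ we therefore have $W=0$, with $J=-t_k$ if $q<0$ and $J=1-t_k$ if $q>0$.

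From now on, integrals in $q$ are over $[-2M,2M]$. By (12),
$$\int W\,dq=1.\tag{13}$$
At $s=s_0$, (9) gives $|\tau^\pm-q|\le3$. The same argument then shows that $W(s_0,q)=0$ for $4\le|q|\le2M$.

Define
$$a_k(s)=\frac13\int\big((\tau^+-q)^3-(\tau^--q)^3\big)\,dq=\int\Big(\frac{W^3}{12}+W\Big(z-\frac q2\Big)^2\Big)dq.$$
The cross term $-\int qWz\,dq$ is a derivative in $s$. Indeed, integration by parts gives
$$Q(s):=\int q^2W\,dq=4M^2-2\int qJ\,dq,$$
so $Q'=-4\int qWz\,dq$ by (12). Since $Q(s_1)\ge0$ and $Q(s_0)\le16$, dropping the term $Wz^2$ yields
$$\int_{s_0}^{s_1}\!\!\int\Big(\frac{W^3}{12}+\frac{q^2W}4\Big)dq\,ds\le\int_{s_0}^{s_1}a_k\,ds+4.\tag{14}$$

For $|q|\le1$, the definitions give
$$u_k(t_k)-O(1)\le\Phi^\pm\le\max u_k+O(1).$$
So the last identity in (12) implies
$$\int_{s_0}^{s_1}\!\!\int\omega\,\frac{W^2-q^2}4\,dq\,ds\le\Omega\big(\max u_k-u_k(t_k)\big)+O(1).\tag{15}$$
Add (14) and (15), and apply Lemma 8 for each $s$, using (13). We obtain
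$$(1+\Omega)\gamma(s_1-s_0)\le\int_{s_0}^{s_1}a_k\,ds+\Omega\big(\max u_k-u_k(t_k)\big)+O(1).\tag{16}$$

### 5.4 Summing over the points

The integral defining $a_k$ may be extended to the full period $|q|\le1/(2\lambda)$, since $W$ vanishes on the added range. By (11) and periodicity,
$$a_k(s)=\frac1{3\lambda}\int_0^1\big((w_k+\lambda)^3-w_{k-1}^3\big)\,dp.$$
On summing over $k$, the cubic terms telescope, and $w_0=w_N=0$. The linear terms vanish by (10). Hence
$$\sum_{k=1}^Na_k(s)=\sum_{k=1}^N\int_0^1w_k^2\,dp+\frac{N\lambda^2}3.$$
Averaging (16) over $k$ and using (10) gives
$$(1+\Omega)\gamma(s_1-s_0)\le\frac1N\sum_{k=1}^N\Big[(\max u_k-\bar u_k)+\Omega\big(\max u_k-u_k(t_k)\big)\Big]+O(1).$$

Apply this also to the reflection $N-1-\sigma$. That replaces $u_k(t)$ by $-u_k(-t)$, and replaces $u_k(t_k)$ by $-u_k(t_k+1/N)=-u_k(t_k)+O(1)$. So
$$(1+\Omega)\gamma(s_1-s_0)\le\frac1N\sum_{k=1}^N\Big[(\bar u_k-\min u_k)+\Omega\big(u_k(t_k)-\min u_k\big)\Big]+O(1).$$
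Adding the two inequalities and dividing by $1+\Omega$ gives
$$d(\sigma)\ge\frac1N\sum_{k=1}^N\operatorname{osc}u_k\ge2\gamma\log\frac N{4M}-O(1).$$
This proves (6). Theorem 2 follows from (5), (6), Proposition 6 and Theorem 1. ∎
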